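\documentclass[11pt,twoside,reqno]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=false]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\df}{def}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}

\begin{document}

\title[Runge approximation by compact curves]{Runge approximation by compact curves in quotients of ${\rm SL}(2,\C)$}
\author{Claude}
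\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a lattice in ${\rm SL}(2,\C)$. We prove that every holomorphic map from an open Riemann surface to $\Gamma\backslash{\rm SL}(2,\C)$ is, on each compact set, a uniform limit of pieces of compact holomorphic curves. An error $\varepsilon$ is achieved in genus $O(\log(1/\varepsilon))$. We also prove that all of Ghys' deformations of the compact quotients contain curves of genus at least two.
\medskip

\noindent
\textsc{R\'esum\'e.}\, Soit $\Gamma$ un r\'eseau de ${\rm SL}(2,\C)$. Toute application holomorphe d'une surface de Riemann ouverte vers $\Gamma\backslash{\rm SL}(2,\C)$ est, sur chaque compact, limite uniforme de morceaux de courbes holomorphes compactes. De plus, toutes les d\'eformations de Ghys des quotients compacts contiennent des courbes de genre au moins deux.
\end{abstract}

\maketitle

\section{Introduction}

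Let $\Gamma$ be a discrete subgroup of $G=\SL(2,\C)$, and consider the complex threefold $M=\Gamma\backslash G$. The Maurer--Cartan form $F^{-1}dF$ of $G$ descends to $M$. Its pullback by a holomorphic map $\psi$ from a compact Riemann surface $\Sigma$ is a differential $\mathfrak{sl}(2,\C)$--system, in other words a holomorphic connection on the trivial rank two bundle over $\Sigma$. The monodromy of this system is the homomorphism $\psi_*\colon\pi_1(\Sigma)\to\pi_1(M)=\Gamma$. In this way the following two are equivalent:
\begin{enumerate}
\item holomorphic maps $\Sigma\to M$;
\item differential $\mathfrak{sl}(2,\C)$--systems on $\Sigma$, together with a $G$--valued fundamental solution, taken modulo $\Gamma$, whose monodromy lies in $\Gamma$.
\end{enumerate}

When $\Gamma$ is a cocompact lattice, $M$ is far from being algebraic. It is not K\"ahler, it has no rational curve, and by a theorem of Huckleberry and Margulis \cite{HM} it has no hypersurface. Huckleberry and Winkelmann \cite{HW} and Ghys \cite{Gh} asked whether it can contain a compact curve of genus at least two. This is known as Margulis' problem, and it motivated the study of the Riemann--Hilbert map in \cite{CDHL}. Biswas, Dumitrescu and S.~Heller \cite{BDH} found an irreducible system with real monodromy. With L.~Heller they then obtained Fuchsian monodromy \cite{BDHH1}, and a first compact quotient containing a curve of higher genus \cite{BDHH2}. Recently Lin and Markovi\'c \cite{LM} proved that every discrete faithful representation of a surface group is the monodromy of a system, on a set of Riemann surfaces which is dense in moduli space. Using the surface subgroups of \cite{KM}, they concluded that every compact quotient contains curves of higher genus.

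In these works the monodromy is prescribed, but the shape of the curve inside $M$ is not. It is natural to ask how plentiful the compact curves are among all the holomorphic curves of $M$. In a projective manifold, holomorphic discs can be approximated by pieces of compact curves \cite{DLS}. A Runge theorem also holds in almost complex manifolds with enough spheres \cite{Go}. On the other hand, a complex torus with this approximation property is a quotient of a Jacobian, and is therefore projective.

Our main result (Theorem \ref{Main}) is that the approximation property holds in $\Gamma\backslash G$ for every lattice $\Gamma$:
\begin{quote}
\emph{Let $\psi_0\colon R\to M$ be a holomorphic map from an open Riemann surface, and let $K\subset R$ be compact. For every small $\varepsilon>0$ there is a compact connected Riemann surface $\Sigma$ of genus $O(\log(1/\varepsilon))$, containing a neighborhood of $K$, and a holomorphic map $\psi\colon\Sigma\to M$ which is $\varepsilon$--close to $\psi_0$ on $K$. Moreover, $\psi_*\colon\pi_1(\Sigma)\to\Gamma$ can be taken to be surjective.}
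\end{quote}
For example, any system on a disc is a limit of holomorphic systems on compact Riemann surfaces with monodromy group $\Gamma$. The surjectivity of $\psi_*$ is the condition required in Ghys' question as it is stated in \cite{BDH}. We also show that the $k$--jets of compact curves of genus at most $240k$ are dense among all $k$--jets of curves in $M$ (Corollary \ref{jets}).

Ghys \cite{Gh} deformed the compact quotients by letting $\Gamma$ act on $G$ from both sides. The resulting threefolds are in general not homogeneous, and their curves no longer correspond to connections on a trivial bundle. Theorem \ref{Ghys} solves Margulis' problem for all of them.

The proofs do not use \cite{LM}, surface subgroups or non-abelian Hodge theory. For the approximation theorem, the only property of $\Gamma$ that we need is that its limit set is all of $\PP^1$. We do not treat groups with a smaller limit set, and we do not claim that $\psi$ is an embedding.

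The method is as follows. The space $\PP^3$ of binary cubics compactifies $G/H$, where $H$ is a group of order $12$. We first approximate $\psi_0$ by an algebraic curve of cubics. This curve leaves $G/H$ along finitely many cylinders, each pointing towards a point of $\PP^1$. We join the cylinders in pairs using large elements of $\Gamma$, and remove $H$ by a finite covering. Curves in equivariant compactifications of $G/H$ were used by Hitchin \cite{Hi} to solve Painlev\'e equations. The removal of a finite monodromy by a covering is a key step of \cite{BDH}.

Section \ref{sec:prem} contains preliminaries. In Section \ref{sec:cubics} we construct unobstructed curves of cubics by attaching lines, a technique of \cite{KMM,GHS}. In Section \ref{sec:glue} we join the ends. The two theorems are proved in Sections \ref{sec:main} and \ref{sec:ghys}.

\section{Preliminaries}\label{sec:prem}

We write $\g=\mathfrak{sl}(2,\C)$ and, for $z\in\C^*$,
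\[
[z]=\begin{pmatrix}z&0\\0&z^{-1}\end{pmatrix},\qquad w=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.
\]
Thus $w[z]w^{-1}=[z^{-1}]$. The group $G$ acts on $\PP^1$ by M\"obius transformations.

\subsection{Equivariant curves and their ends}

Let $\Lambda$ be a subgroup of $G\times G$, with the discrete topology, acting on $G$ by $(g,h)\cdot F=gFh^{-1}$. A \emph{$\Lambda$--curve} on a Riemann surface $Y$ is a principal $\Lambda$--covering $\wt Y\to Y$, not necessarily connected, together with an equivariant holomorphic map $F\colon\wt Y\to G$. The compositions of $F$ with local sections of the covering are the \emph{branches} of $F$.

The maps $v\colon\wt Y\to\g$ with $v((g,h)y)=hv(y)h^{-1}$ are the sections of a flat bundle $\cE$ on $Y$. For such a $v$ the map $Fe^v$ is again equivariant. The form $F^{-1}dF$ takes values in $\cE$.

Now let $Y=C\setminus P$, where $C$ is a compact Riemann surface, possibly disconnected, and $P$ is finite.

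\begin{definition}\label{def:end}
A point of $P$ is a \emph{logarithmic end} with exponents $(\sigma_1,\sigma_2)\in\C^2$ if, for some coordinate $x$ centered at this point, $F$ has a branch
\begin{equation}\label{end}
F=g\,[x^{\sigma_1}]\,\Phi(x)\,[x^{-\sigma_2}]\,h^{-1}
\end{equation}
over the universal cover of the punctured disc, where
\begin{enumerate}
\item $g,h\in G$, the map $\Phi$ is holomorphic at $x=0$ with values in $G$, and $\Phi(0)$ is upper triangular;
\item the holonomy of the covering around $x=0$, for this branch, is
\[
\lambda=\bigl(g[e^{2\pi i\sigma_1}]g^{-1},\ h[e^{2\pi i\sigma_2}]h^{-1}\bigr)\in\Lambda .
\]
\end{enumerate}
\end{definition}

Assume that all the ends are logarithmic. We extend $\cE$ to a holomorphic vector bundle on $C$ by declaring its sections near an end to be
\begin{equation}\label{ext}
v=h\,[x^{\sigma_2}]\,\varphi(x)\,[x^{-\sigma_2}]\,h^{-1},
\end{equation}
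with $\varphi$ holomorphic and $\varphi(0)$ upper triangular. Replacing $F$ by $Fe^v$ then replaces $\Phi$ by $\Phi e^\varphi$. The value of $F^{-1}dF$ on $x\partial_x$ corresponds to
\[
\varphi=\Phi^{-1}{\rm diag}(\sigma_1,-\sigma_1)\Phi+x\Phi^{-1}\tfrac{d\Phi}{dx}-{\rm diag}(\sigma_2,-\sigma_2),
\]
which is upper triangular at $0$. So $F^{-1}dF$ is a homomorphism $T_C(-P)\to\cE$.

\begin{definition}
The $\Lambda$--curve is \emph{unobstructed} if the induced map $H^1(C,T_C(-P))\to H^1(C,\cE)$ is surjective.
\end{definition}

\subsection{Binary cubics}\label{ss:cubics}

Identify $\PP^3=\PP({\rm Sym}^3\C^2)$ with the space of effective divisors of degree three on $\PP^1$. Let $\Delta\subset\PP^3$ be the discriminant, a quartic surface. Its complement is the orbit $G/H$ of $o=\{0,1,-1\}$, and $H$ has order $12$. The image of $H$ in the M\"obius group is generated by $z\mapsto-z$ and $z\mapsto(z+1)/(1-3z)$. Both commute with the involution $z\mapsto-1/(3z)$, which is the action of $w^{-1}[\sqrt3]$. Hence
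\[
\wh H=\bigl\langle H,\ w^{-1}[\sqrt3]\bigr\rangle
\]
has order $24$.

The divisors with a double point and a simple point form a single orbit $\Delta_0$. Its complement in $\Delta$ is the twisted cubic. Let $\xi\colon\Delta_0\to\PP^1$ be the map giving the double point.

Let $c(x)$ be the divisor of the cubic $z-xz^3$. Then $c(x)=[x^{-1/4}]\cdot o$ for $x\neq0$, and $c(0)=\{0,\infty,\infty\}$. Put
\begin{equation}\label{chart}
\chi(x,\alpha,\beta)=\begin{pmatrix}1&0\\ \beta&1\end{pmatrix}\begin{pmatrix}1&\alpha\\0&1\end{pmatrix}\cdot c(x).
\end{equation}
At the origin the three partial derivatives of $\chi$ are nonzero multiples of $z^3$, $1$ and $z^2$ modulo $z$. So $\chi$ is a chart of $\PP^3$ at $c(0)$. In it $\Delta=\{x=0\}$ and $\xi=1/\beta$. At the point $c(x)$, the vector fields generated by
$\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$,
$\left(\begin{smallmatrix}0&0\\1&0\end{smallmatrix}\right)$ and
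$\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)$ are respectively
\begin{equation}\label{fields}
\partial_\alpha,\qquad\partial_\beta,\qquad-4x\partial_x .
\end{equation}
In particular, their exterior product is a $G$--invariant section of $\bigwedge^3T_{\PP^3}$ with divisor $\Delta$.

\subsection{Groups with full limit set}

We say that a discrete subgroup $\Gamma\subset G$ has \emph{full limit set} if its limit set is $\PP^1$. Lattices have this property, and so do their infinite normal subgroups. Such a group fixes no point of $\PP^1$.

\begin{lemma}\label{limit}
Let $\Gamma$ have full limit set, and let $g,g'\in G$. There are sequences $g_k\to g$ and $g'_k\to g'$ in $G$, and $z_k\to0$ in $\C^*$, such that
\[
g'_k\,w^{-1}[z_k]\,g_k^{-1}\in\Gamma .
\]
\end{lemma}

\begin{proof}
Consider the closure of the image of $\Gamma$ in the projective space of $2\times2$ matrices. By assumption it contains rank one matrices with any prescribed image. It is stable under taking adjugates, so it also contains rank one matrices with any prescribed kernel. If $A$ and $B$ are two of its rank one elements, then $A\gamma B\neq0$ for some $\gamma\in\Gamma$, because $\Gamma$ has no fixed point. This product lies in the closure, and it has the image of $A$ and the kernel of $B$. So the closure contains all the matrices of rank one.

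Choose $\gamma_k\in\Gamma$ such that $wg'^{-1}\gamma_kg$ converges projectively to $\left(\begin{smallmatrix}0&0\\0&1\end{smallmatrix}\right)$, and write
\[
wg'^{-1}\gamma_kg=\begin{pmatrix}a&b\\c&d\end{pmatrix}
=\begin{pmatrix}1&b/d\\0&1\end{pmatrix}[d^{-1}]\begin{pmatrix}1&0\\c/d&1\end{pmatrix}.
\]
Here $d^{-1}$, $b/d$ and $c/d$ tend to $0$. Take $z_k=d^{-1}$, and absorb the two unipotent factors into $g'$ and $g$.
\end{proof}

\section{Curves of binary cubics}\label{sec:cubics}

Let $C$ be a compact connected Riemann surface, and let $\wt C\to C$ be a principal $\Gamma$--covering. Let $\cV$ be the associated flat bundle with fiber ${\rm Sym}^3\C^2$. An equivariant holomorphic map $f\colon\wt C\to\PP^3$ is given by a line bundle $L$ on $C$ and a nowhere vanishing section of $\cV\otimes L$. We call $d=\deg L$ the degree of $f$. Convergence of such maps means convergence of the corresponding sections of $\PP(\cV)$.

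We say that $f$ is \emph{transverse} if it is an immersion, avoids the twisted cubic, and is transverse to $\Delta_0$. Then $f^{-1}(\Delta)$ projects to a set $P\subset C$ of $4d$ points. The bundle $f^*T_{\PP^3}$ and the normal bundle $N=f^*T_{\PP^3}/T_C$ descend to $C$. At each point of $P$ the line $\ker d\xi\subset T\Delta_0$ defines a line in the fiber of $N$. Let
\[
N'\subset N
\]
be the sheaf of sections whose values on $P$ lie in these lines. By Section \ref{ss:cubics} we have $\bigwedge^2N\cong\Omega^1_C(P)$, and therefore
\begin{equation}\label{det}
\textstyle\bigwedge^2N'\cong\Omega^1_C .
\end{equation}
By Riemann--Roch, $h^0(N')=h^1(N')$. We call this number the \emph{defect} of $f$, and denote it by $\df(f)$.

A transverse map $f$ defines a $(\Gamma\times H)$--curve on $C\setminus P$. Its covering is
\begin{equation}\label{cover}
\wt Y=\{(y,F)\in\wt C\times G\ \mid\ F\cdot o=f(y)\},\qquad(\gamma,h)(y,F)=(\gamma y,\gamma Fh^{-1}),
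\end{equation}
and its map to $G$ is the second projection.

\begin{lemma}\label{dictionary}
All the ends of this curve are logarithmic, with exponents $(0,\frac14)$ and with $h={\rm Id}$ in \eqref{end}. The curve is unobstructed if and only if $\df(f)=0$.
\end{lemma}

\begin{proof}
By transversality, near a point of $P$ we can write $f=g\cdot\chi(x,\alpha(x),\beta(x))$, where $x$ is a coordinate on $C$ and $\alpha(0)=\beta(0)=0$. So $F=g\Phi(x)[x^{-1/4}]$ is a branch, where $\Phi$ is the product of the two matrices in \eqref{chart}. We have $\Phi(0)={\rm Id}$, and the holonomy is $({\rm Id},[i])$.

The map $v\mapsto\frac{d}{d\epsilon}\big|_{\epsilon=0}Fe^{\epsilon v}\cdot o$ identifies $\cE$ with $f^*T_{\PP^3}$ over $C\setminus P$, and sends $F^{-1}dF$ to $df$. By \eqref{ext} and \eqref{fields}, near an end the image of $\cE$ is generated by the translates of $\partial_\alpha$, $x\partial_\beta$ and $x\partial_x$ under $g\Phi(x)$. So it consists of the sections whose value at $x=0$ lies in $\ker d\xi$. This gives an exact sequence
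\[
0\longrightarrow T_C(-P)\longrightarrow\cE\longrightarrow N'\longrightarrow0 .
\]
Hence the cokernel of $H^1(T_C(-P))\to H^1(\cE)$ is $H^1(N')$.
\end{proof}

\begin{lemma}\label{lines}
A general line through any given point of $\PP^3\setminus\Delta$ is transverse and has defect zero.
\end{lemma}

\begin{proof}
Let $\ell$ be a transverse line, spanned by two cubics $Q_1$ and $Q_2$. The double points $\xi_1,\dots,\xi_4$ of the four elements of $\ell\cap\Delta$ are distinct, since $\ell\not\subset\Delta$. They are the roots of the Wronskian $Q_1Q_2'-Q_1'Q_2$, regarded as a binary quartic. The tangent space to the Grassmannian at $\ell$ is $H^0(N)$, and $H^0(N')$ is the kernel of the differential of $\ell\mapsto(\xi_1,\dots,\xi_4)$.

The Wronskian is linear in the Pl\"ucker coordinates, and it is never zero for independent $Q_1,Q_2$. So it defines a finite morphism ${\rm Gr}(2,4)\to\PP^4$, which is \'etale at a general point. Thus the transverse lines of defect zero form a nonempty Zariski open set. This set is $G$--invariant, and $G$ is transitive on $\PP^3\setminus\Delta$.
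\end{proof}

\begin{lemma}\label{comb}
Let $f$ be a transverse map of degree $d$, given by a section $s$ of $\cV\otimes L$, and assume that $H^1(\cV\otimes L)=0$.
\begin{enumerate}
\item We have $\df(f)\le4d$.
\item Assume that $\df(f)>0$, and let $K\subsetneq C$ be compact. Then $f$ is a uniform limit on $K$ of transverse maps of smaller defect, given by sections of $\cV\otimes L(y)$ for some $y\in C$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the Euler sequence, $N$ is a quotient of $\cV\otimes L$. So $H^1(N)=0$ and $h^0(N')\le h^0(N)=4d$. This proves (1).

For (2), take $0\neq\nu\in H^0(N')$ and a point $y\notin K\cup P$ with $\nu(y)\neq0$. Near $y$, trivialize $\wt C$ and $L$, and choose a coordinate $t$ centered at $y$. By Lemma \ref{lines} there is a transverse line $\ell$ of defect zero through $f(y)$ whose direction, together with $\nu(y)$, spans the fiber $N_y$. Let $\ell$ be spanned by $s(y)$ and $e_0$. As $H^1(\cV\otimes L)=0$, there is a meromorphic section $e$ of $\cV\otimes L$ whose only polar part is $e_0/t$. For small $\eta\neq0$, let $f_\eta$ be the map given by the section $s+\eta e$ of $\cV\otimes L(y)$. It converges to $f$ on $K$ as $\eta\to0$.

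Let $\mathcal C$ be the blow-up of $C\times\{|\eta|<\eta_0\}$ at $(y,0)$, with $\eta_0$ small. The maps $f_\eta$ extend holomorphically to $\mathcal C$. The extension, which we denote by $\mathbf f$, sends the exceptional curve isomorphically onto $\ell$. So the central fiber is $C\cup\ell$. At its node we have coordinates $(t,u)$ with $\eta=tu$, and the derivatives $\mathbf f_t$ and $\mathbf f_u$ are independent. It follows that $f_\eta$ is transverse for small $\eta\neq0$, and that $(\mathbf f,\eta)$ is an immersion. Let $\cN$ be the normal bundle of this immersion, a rank two bundle on $\mathcal C$. Define $\cN'\subset\cN$ by the same condition as $N'$, imposed along the smooth divisor $\mathbf f^{-1}(\Delta)$. This divisor is transverse to the fibers. So $\cN'$ is a vector bundle, and it restricts to the bundle $N'$ of $f_\eta$ on the fiber over $\eta\neq0$. By semicontinuity, it is enough to prove that
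\begin{equation}\label{drop}
h^0(C\cup\ell,\,\cN')<h^0(C,N').
\end{equation}

Near the node, $\cN$ is the quotient of $\mathbf f^*T_{\PP^3}\oplus\cO\,\partial_\eta$ by the relations
\[
\mathbf f_t+u\,\partial_\eta=0,\qquad\mathbf f_u+t\,\partial_\eta=0 .
\]
So $\cN|_C$ is generated by $N$ and $\mathbf f_u/t$, while $\cN|_\ell$ is generated by the normal bundle of $\ell$ and $\mathbf f_t/u$. Let $\mathfrak l$ be the image of $T_{f(y)}\PP^3$ in the fiber of $\cN$ at the node. On either component, a section of $\cN$ comes from the normal bundle of that component if and only if its value at the node lies in $\mathfrak l$.

Let $\zeta$ be a section of $\cN'$ on $C\cup\ell$. Then $\zeta|_C$ is a meromorphic section of $N'$ with at most a simple pole at $y$, in the direction of $\mathbf f_u$. By \eqref{det}, $\zeta|_C\wedge\nu$ is a one-form on $C$ with at most one simple pole. The residue theorem shows that it has no pole. Since $\mathbf f_u\wedge\nu(y)\neq0$, we get $\zeta|_C\in H^0(C,N')$.

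The value of $\zeta$ at the node therefore lies in $\mathfrak l$. Hence $\zeta|_\ell$ is a section of the bundle $N'$ of the line $\ell$, and so $\zeta|_\ell=0$. In particular $\zeta$ vanishes at the node. This means that the value of $\zeta|_C$ in $N_y$ is a multiple of $\mathbf f_u$. Consequently $\zeta\mapsto\zeta|_C$ is injective, and its image does not contain $\nu$. This proves \eqref{drop}.
\end{proof}

\begin{proposition}\label{approx}
Assume that $H^1(\cV\otimes L)=0$, and that the global sections of $\cV\otimes L$ generate its $1$--jets at every point. Let $s$ be a section of $\cV\otimes L$ without zeros on a compact set $K\subsetneq C$. Then the map defined by $s$ is a uniform limit on $K$ of transverse maps of defect zero whose degree $d$ satisfies $\deg L\le d\le5\deg L$.
\end{proposition}

\begin{proof}
Each of the following conditions has codimension at least two in the space of $1$--jets at a point: the section vanishes; the map is not immersive; it meets the twisted cubic; it is tangent to $\Delta_0$. Since $\dim C=1$, a general perturbation of $s$ defines a transverse map. Its defect is at most $4\deg L$, by Lemma \ref{comb}(1). Now apply Lemma \ref{comb}(2) at most $4\deg L$ times. The vanishing of $H^1$ persists when $L$ is replaced by $L(y)$.
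\end{proof}

\section{Joining the ends}\label{sec:glue}

Consider an unobstructed $\Lambda$--curve $F$ on $C\setminus P$, where $P$ meets every component of $C$. Assume that the ends are grouped in pairs, and that the two ends of each pair have the same exponents. We denote their data in \eqref{end} by $(x,g,h,\Phi)$ and $(x',g',h',\Phi')$, and we omit the index of the pair.

Let $K\subset C\setminus P$ be compact. Rescaling $x$ replaces $\Phi(x)$ by $[r^{\sigma_1}]\Phi(rx)[r^{-\sigma_2}]$. So we may assume that the coordinates and the maps $\Phi,\Phi'$ are defined near the closed unit discs, that these discs are disjoint from each other and from $K$, and that the diagonal entries of $\Phi$ and $\Phi'$ do not vanish on them. Let $C^\circ$ be the complement of the open unit discs.

To each pair we attach parameters
\[
(p,q,\wt g,\wt g')\in\C^2\times G^2,
\]
with the convention that $(\wt g,\wt g')=(g,g')$ unless $\sigma_1=0$. Let $\mathbf m$ be the collection of all these parameters. Let $\mathbf m_0$ be its value given by $(0,0,g,g')$ for every pair.

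\begin{proposition}\label{glue}
There is a neighborhood $\mathcal U$ of $\mathbf m_0$ and, for each pair, a holomorphic function $\kappa\colon\mathcal U\to\C^*$, with the following property. Let $\mathbf m\in\mathcal U$, and assume that for each pair there are $\tau\in\C$ and $z_1,z_2\in\C^*$ such that
\begin{gather}
z_1z_2=p,\qquad z_1/z_2=\kappa(\mathbf m),\qquad e^\tau=pq,\label{close1}\\
\vartheta:=\bigl(\wt g'w^{-1}[z_1e^{-\sigma_1\tau}]\wt g^{-1},\ h'w^{-1}[z_2e^{-\sigma_2\tau}]h^{-1}\bigr)\in\Lambda .\label{close2}
\end{gather}
Then there is a $\Lambda$--curve on a compact Riemann surface $X$, which is obtained topologically from $C^\circ$ by attaching an annulus to each pair of boundary circles. The complex structures of $X$ and $C$ agree near $K$. Over $C^\circ$ the covering is the given one and the map is $Fe^v$, where $v\to0$ uniformly as $\mathbf m\to\mathbf m_0$.
\end{proposition}

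\begin{proof}
\emph{The unknowns.} Take an open set which meets every component of $C$, and whose closure misses $K$ and the closed discs. By Serre duality and the identity theorem, the smooth Beltrami differentials supported in it span $H^1(C,T_C(-P))$. Fix a finite dimensional space $B$ of them which still spans. The unknowns, all of them small, are:
\begin{itemize}
\item an element $\mu\in B$;
\item a section $v$ of $\cE$ over $C^\circ$, of H\"older class $C^{1,1/2}$;
\item at each end, a map $\varphi$ of class $C^{1,1/2}$ from the closed unit disc to $\g$, holomorphic inside, with $\varphi(0)$ upper triangular.
\end{itemize}

\emph{The map on an annulus.} For a given pair, write
\[
\Phi e^{\varphi}=\begin{pmatrix}a&b\\c&d\end{pmatrix},\qquad
\Phi'e^{\varphi'}=\begin{pmatrix}a'&b'\\c'&d'\end{pmatrix},\qquad
\kappa=\frac{d'(0)}{a(0)} .
\]
Here $c(0)=c'(0)=0$, and $a$ and $d'$ have no zeros. For small $pq\neq0$ consider the annulus
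\[
\mathcal A=\{(x,x')\mid xx'=pq,\ |x|\le1,\ |x'|\le1\}.
\]
Define two holomorphic maps $\Psi,\Psi'\colon\mathcal A\to G$ by
\begin{align*}
\Psi_{11}&=a(x)d'(x')/d'(0),&\Psi_{12}&=b(x)-c'(x')/p,&\Psi_{21}&=c(x)-p\,b'(x'),\\
\Psi'_{22}&=d'(x')a(x)/a(0),&\Psi'_{12}&=b'(x')-c(x)/p,&\Psi'_{21}&=c'(x')-p\,b(x).
\end{align*}
The remaining entries are determined by the determinant. We have $\Psi'_{22}=\kappa\Psi_{11}$, $\Psi'_{12}=-\Psi_{21}/p$ and $\Psi'_{21}=-p\Psi_{12}$. So, whenever $z_1z_2=p$ and $z_1/z_2=\kappa$,
\begin{equation}\label{trans}
\Psi'=w^{-1}[z_1]\,\Psi\,[z_2]^{-1}w .
\end{equation}

On the circle $|x|=1$ we have $x'=pq/x$ and
\[
\frac{c'(x')}{p}=\frac qx\cdot\frac{c'(x')}{x'} .
\]
Since $c'(0)=0$, the restriction of $\Psi$ to this circle is a holomorphic function of $(\varphi,\varphi',p,q)$, with values in $C^{1,1/2}$, on a full neighborhood of the origin. For $p=q=0$ it equals $\Phi e^\varphi$. Likewise the restriction of $\Psi'$ to $|x'|=1$ is holomorphic in these variables, and equals $\Phi'e^{\varphi'}$ for $p=q=0$.

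\emph{The equations.} Put $\wh F=Fe^v$. We require that
\begin{align}
\wh F^{-1}\overline\partial\wh F-\mu\,\wh F^{-1}\partial\wh F&=0&&\text{on }C^\circ,\label{eq1}\\
\wh F&=\wt g\,[x^{\sigma_1}]\Psi[x^{-\sigma_2}]h^{-1}&&\text{on }|x|=1,\label{eq2}\\
\wh F&=\wt g'[x'^{\sigma_1}]\Psi'[x'^{-\sigma_2}]h'^{-1}&&\text{on }|x'|=1,\label{eq3}
\end{align}
where on each circle we use the branch in \eqref{end}. The function $v^\flat=[x^{-\sigma_2}]h^{-1}vh[x^{\sigma_2}]$ is single valued on $|x|=1$. By our convention on $\wt g$, equation \eqref{eq2} reads
\[
v^\flat-\log\bigl(\Phi^{-1}g^{-1}\wt g\,\Psi\bigr)=0,
\]
and similarly for \eqref{eq3}. So the equations are given by a holomorphic map between Banach spaces. Its target consists of the $C^{0,1/2}$ forms of type $(0,1)$ on $C^\circ$ with values in $\cE$, together with the $C^{1,1/2}$ maps from the circles to $\g$. For $\mathbf m=\mathbf m_0$ the origin is a solution, and the linearization there is
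\[
(\mu,v,\varphi)\longmapsto\bigl(\overline\partial v-\mu F^{-1}dF,\ (v^\flat-\varphi)|_{\partial C^\circ}\bigr).
\]

This operator is surjective. Indeed, arbitrary boundary data can be extended to a section over $C^\circ$, so it suffices to reach the elements $(\omega,0)$. Extend $\omega$ by zero to $C$. As the curve is unobstructed, there is $\mu\in B$ for which the class of $\omega+\mu F^{-1}dF$ in $H^1(C,\cE)$ vanishes. So this form is $\overline\partial$ of a section of $\cE$ on $C$. By the H\"older estimates for the Cauchy transform, this section is continuous, and it is of class $C^{1,1/2}$ up to the boundary on both sides of each circle. Its restrictions to $C^\circ$ and to the discs give $v$ and, through \eqref{ext}, the maps $\varphi$.

The kernel has dimension at most $\dim B+h^0(\cE)$, so it has a closed complement. The implicit function theorem now gives a solution $(\mu,v,\varphi)$ which depends holomorphically on $\mathbf m\in\mathcal U$ and vanishes at $\mathbf m_0$. This defines the functions $\kappa(\mathbf m)$.

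\emph{The closed curve.} Assume \eqref{close1} and \eqref{close2}. Give $C^\circ$ the complex structure defined by $\mu$. By \eqref{eq1} the map $\wh F$ is holomorphic for it. Since $\mu$ vanishes near the boundary, we can attach the annuli $\mathcal A$ using the coordinates $x$ and $x'$. This gives $X$.

On $\mathcal A$ take the $\Lambda$--curve with holonomy $\lambda$ and branch $\wt g[x^{\sigma_1}]\Psi[x^{-\sigma_2}]h^{-1}$. By \eqref{eq2} it agrees with $\wh F$ along $|x|=1$. Set $\log x'=\tau-\log x$. Then \eqref{trans} gives
\[
\wt g'[x'^{\sigma_1}]\Psi'[x'^{-\sigma_2}]h'^{-1}
=\vartheta\cdot\bigl(\wt g[x^{\sigma_1}]\Psi[x^{-\sigma_2}]h^{-1}\bigr).
\]
Moreover $\vartheta\lambda^{-1}\vartheta^{-1}$ is the holonomy $\lambda'$ at the second end. So $\vartheta\in\Lambda$ identifies the two coverings along $|x'|=1$, and by \eqref{eq3} the two maps agree there. The resulting equivariant map is continuous, and holomorphic off the circles. By Morera's theorem it is holomorphic.
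\end{proof}

\section{Compact curves in $\Gamma\backslash\SL(2,\C)$}\label{sec:main}

In this section $\Gamma\subset G$ is a discrete subgroup with full limit set. We fix a Riemannian metric on $M=\Gamma\backslash G$.

\begin{proposition}\label{closing}
Let $f\colon\wt C\to\PP^3$ be a transverse map of degree $d\ge1$ and defect zero, and let $K\subset C\setminus P$ be compact. Let $\wt Y$ be as in \eqref{cover}, and let $\Sigma^\circ$ be the restriction to $C^\circ$ of the $H$--covering $\Gamma\backslash\wt Y$. Then there are compact Riemann surfaces $\Sigma_k\supset\Sigma^\circ$, possibly disconnected, and holomorphic maps $\psi_k\colon\Sigma_k\to M$, such that:
\begin{enumerate}
\item every component of $\Sigma_k$ has genus at most $24({\rm genus}(C)+2d)$;
\item the complex structures of $\Sigma_k$ and $\Sigma^\circ$ agree over a neighborhood of $K$;
\item on $\Sigma^\circ$ the map $\psi_k$ is induced by $Fe^{v_k}$, where $v_k\to0$ uniformly.
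\end{enumerate}
\end{proposition}

\begin{proof}
Extend the structure group of $\wt Y$ to $\Lambda=\Gamma\times\wh H$, and group the $4d$ ends in pairs in any way. By Lemma \ref{dictionary} we can apply Proposition \ref{glue}, with $\sigma_1=0$, $\sigma_2=\frac14$ and $h=h'={\rm Id}$.

For each pair take $g_k,g'_k,z_k$ as in Lemma \ref{limit}. Let $\mathcal D\subset(\C^*)^{2d}$ be a closed polydisc centered at the vector of the values $\kappa(\mathbf m_0)$. For a point of $\mathcal D$, with coordinate $\zeta$ for a given pair, define $\mathbf m$ by
\[
p=\frac{z_k^2}{\zeta},\qquad q=\frac{z_k^2}{9\zeta^3},\qquad\wt g=g_k,\qquad\wt g'=g'_k .
\]
Then $\mathbf m\to\mathbf m_0$ uniformly on $\mathcal D$ as $k\to\infty$. So for large $k$ the functions $\kappa(\mathbf m)$ map $\mathcal D$ into itself. By Brouwer's theorem there is a point at which $\zeta=\kappa(\mathbf m)$ for all the pairs.

Take $z_k$ and $z_k/\zeta$ as the numbers $z_1$ and $z_2$ of Proposition \ref{glue}, and choose $\tau$ with $e^{\tau/4}=z_k/(\sqrt3\,\zeta)$. Then \eqref{close1} holds, and
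\[
\vartheta=\bigl(g'_kw^{-1}[z_k]g_k^{-1},\ w^{-1}[\sqrt3]\bigr)\in\Gamma\times\wh H .
\]
We obtain a $\Lambda$--curve $\wt X\to G$ on a surface $X$ of genus ${\rm genus}(C)+2d$. The quotient $\Sigma_k=\Gamma\backslash\wt X$ is an unramified covering of $X$ of degree $24$, and it contains $\Sigma^\circ$. The map $\wt X\to G$ descends to $\psi_k\colon\Sigma_k\to M$.
\end{proof}

\begin{theorem}\label{Main}
Let $\Gamma\subset\SL(2,\C)$ be a discrete subgroup with full limit set, and let $\Gamma_0\subset\Gamma$ be a finitely generated subgroup. Let $R$ be a Riemann surface without compact components, $\psi_0\colon R\to M=\Gamma\backslash\SL(2,\C)$ a holomorphic map, and $K\subset R$ a compact set.

Then there are a neighborhood $W$ of $K$ and a constant $c>0$ with the following property. For every $0<\varepsilon<\frac12$ there are a compact connected Riemann surface $\Sigma$, a holomorphic embedding $\iota\colon W\to\Sigma$ and a holomorphic map $\psi\colon\Sigma\to M$ such that:
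\begin{enumerate}
\item ${\rm dist}(\psi\circ\iota,\psi_0)<\varepsilon$ on $W$;
\item the genus of $\Sigma$ is at most $c\log(1/\varepsilon)$;
\item the image of $\psi_*\colon\pi_1(\Sigma)\to\Gamma$ contains a conjugate of $\Gamma_0$.
\end{enumerate}
If $\Gamma$ is a lattice, one can take $\Gamma_0=\Gamma$, so that $\psi_*$ is surjective.
\end{theorem}

\begin{proof}
It suffices to treat small $\varepsilon$, and to obtain (1) with a bound $O(\varepsilon)$.

\emph{Step 1: a compact surface.} Choose compact subsets $K_1$ and $K_2$ of $R$ with real analytic boundary, such that $K$ lies in the interior $W$ of $K_1$, and $K_1$ lies in the interior of $K_2$. Pulling back $G\to M$ by $\psi_0$ gives a principal $\Gamma$--covering of $K_2$, with an equivariant map $F_0$ to $G$. The double of $K_2$ retracts onto $K_2$, so the covering extends to the double.

Outside $K_2$, take the connected sum of the components of the double. Then, inside one small disc, take further connected sums with tori which carry $\Gamma$--coverings whose holonomies are generators of $\Gamma_0$. We get a compact connected Riemann surface $C\supset K_2$, and an extension $\wt C\to C$ of the covering whose holonomy group $\Gamma_C$ contains $\Gamma_0$. If $Q$ is a cubic with divisor $o$, then $s_0=F_0\cdot Q$ is a nowhere vanishing holomorphic section of $\cV$ near $K_1$.

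Let $K_0\subset C\setminus K_2$ be a closed disc, and trivialize $\wt C$ near it. By Zariski's theorem \cite{Za}, for a general line $\ell$ the homomorphism
\[
\pi_1(\ell\setminus\Delta)\longrightarrow\pi_1(\PP^3\setminus\Delta)=H
\]
is surjective. Identify $K_0$ with the complement in $\ell$ of a small disc disjoint from $\Delta$. Define $s_0$ near $K_0$ to be a nowhere vanishing lift of this identification. Fix finitely many based loops in $K_0\setminus\Delta$ whose classes generate $H$. None of these choices depends on $\varepsilon$.

\emph{Step 2: algebraic approximation.} Put $K'=K_0\cup K_1$. Let $D\subset C\setminus K'$ be a finite set which meets every component of $C\setminus K'$. Embed the affine curve $C\setminus D$ as a closed subvariety of some $\C^n$. The set $K'$ is holomorphically convex in $C\setminus D$, hence polynomially convex in $\C^n$. The bundle $\cV$ has trivial determinant, so it is algebraically trivial on $C\setminus D$. The four components of $s_0$ extend holomorphically to a neighborhood of $K'$ in $\C^n$, because a closed submanifold of $\C^n$ is a holomorphic retract of a neighborhood.

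We use the Bernstein--Walsh--Siciak theorem \cite{Si}: a function holomorphic near a polynomially convex compact set is approximated on it by polynomials of degree $j$, with an error that decays exponentially in $j$. Polynomials of degree $j$ have poles of order $O(j)$ on $D$. So there is a section $s$ of $\cV\otimes\cO(mD)$, with $m=O(\log(1/\varepsilon))$, which is $\varepsilon$--close to $s_0$ on $K'$. We may take $m$ larger than a fixed constant, so that Proposition \ref{approx} applies. It gives a transverse map $f$ of defect zero and degree $1\le d=O(\log(1/\varepsilon))$, which is $O(\varepsilon)$--close on $K'$ to the map defined by $s_0$.

\emph{Step 3: conclusion.} Over $K_1$ we have $f=F_0e^{v_0}\cdot o$ for a unique holomorphic map $v_0\colon K_1\to\g$ of size $O(\varepsilon)$. In particular $K_1\cap P=\emptyset$. Apply Proposition \ref{closing} with the compact set $K_1$. The map $F_0e^{v_0}$ defines a section $\iota$ of $\Sigma^\circ\to C^\circ$ over $K_1$.

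The holonomy group of $\wt Y$ is a subgroup of $\Gamma\times H$ which projects onto $\Gamma_C$. It contains $\{{\rm Id}\}\times H$, because of the loops in $K_0$. So it equals $\Gamma_C\times H$. Therefore $\Sigma^\circ$ is connected, and the $\Gamma$--covering of $\Sigma^\circ$ given by $\wt Y$ has holonomy group $\Gamma_C$.

For large $k$, let $\Sigma$ be the component of $\Sigma_k$ containing $\Sigma^\circ$, and let $\psi$ be the restriction of $\psi_k$. Then $\psi\circ\iota$ is induced by $F_0e^{v_0}e^{v_k}$, which gives (1). The bound on $d$ gives (2). Over $\Sigma^\circ$, the pullback of $G\to M$ by $\psi$ is the covering given by $\wt Y$, which gives (3).
\end{proof}

\begin{corollary}\label{jets}
Let $k\ge1$. The $k$--jets of those holomorphic germs $(\C,0)\to M$ which factor through a compact Riemann surface of genus at most $240k$ are dense in the space of all $k$--jets.
\end{corollary}

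\begin{proof}
Represent a given jet by a germ $F_0\colon(\C,0)\to G$. Take $C=\PP^1$ with the trivial covering, and $L=\cO(k)$. Let $s$ be the Taylor polynomial of degree $k$ of $F_0\cdot Q$. On a small closed disc $K$ around $0$ it defines a map $F_1\cdot o$, where $F_1$ has the same $k$--jet as $F_0$. Apply Propositions \ref{approx} and \ref{closing}, with $d\le5k$. As in Step 3 above, the projection of $F_1$ to $M$ is a uniform limit on $K$ of maps which factor through surfaces of genus at most $24\cdot10k$. The jets converge by Cauchy's estimates.
\end{proof}

The linear growth in $k$ cannot be improved. A $k$--jet determines the $(k-1)$--jet of $F^{-1}dF$, which depends on $3k$ parameters. The pointed curves of genus $g$, equipped with a system and the $k$--jet of a parametrization, form an algebraic family of dimension $6g-2+k$. So density requires curves of genus larger than $k/3$.

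\section{Compact curves in Ghys' threefolds}\label{sec:ghys}

Let $\Gamma\subset G$ be a torsion-free cocompact lattice. Let $u\colon\Gamma\to G$ be a homomorphism whose graph $\Lambda\subset G\times G$ acts freely and properly discontinuously on $G$. Ghys \cite{Gh} proved that this holds for all $u$ near the trivial homomorphism. Put $M(u,\Gamma)=\Lambda\backslash G$. When $u$ is injective we build a curve from two pairs of pants, in the spirit of \cite{GKM}.

\begin{lemma}\label{pants}
Let $\rho=(\rho_1,\rho_2)\colon\pi_1(\PP^1\setminus\{0,1,\infty\})\to\Lambda$ be a homomorphism with $\rho_1$ and $\rho_2$ irreducible. Suppose that the holonomy at each puncture has been written in the form of Definition \ref{def:end}(2). Then there is an unobstructed $\Lambda$--curve with holonomy $\rho$ whose ends are logarithmic, with the given $g,h,\sigma_1,\sigma_2$.
\end{lemma}

\begin{proof}
Extend the flat rank two bundle of $\rho_1$ to $\PP^1$, taking the columns of $g[x^{\sigma_1}]$ as a frame at each puncture. The extension has trivial determinant, so it is $\cO(j)\oplus\cO(-j)$ with $j\ge0$. The connection is logarithmic. If $j>0$, the second fundamental form of $\cO(j)$ is a section of $\cO(1-2j)$, and hence vanishes. This contradicts irreducibility.

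So the bundle is trivial. A global frame of determinant one is a $\rho_1$--equivariant map $Y_1$ to $G$. Near each puncture $Y_1=g[x^{\sigma_1}]\Theta_1(x)$, with $\Theta_1$ holomorphic. The first column of $\Theta_1(0)^{-1}$ spans an eigenline of the residue of $Y_1^{-1}dY_1$. The three residues have sum zero. So the three eigenlines are distinct, for otherwise the residues would have a common eigenline and $\rho_1$ would be reducible.

Construct $Y_2=h[x^{\sigma_2}]\Theta_2(x)$ from $\rho_2$ in the same way. After multiplying $Y_2$ on the right by a constant matrix, the two triples of lines coincide. Then $F=Y_1Y_2^{-1}$ has the form \eqref{end}, with $\Phi=\Theta_1\Theta_2^{-1}$. Conjugation by $Y_2$ identifies $\cE$ with the sheaf of traceless endomorphisms of $\cO^{\oplus2}$ which preserve the three lines. This sheaf has Euler characteristic zero and no global section. So $H^1(\cE)=0$.
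\end{proof}

\begin{theorem}\label{Ghys}
Every threefold $M(u,\Gamma)$ contains an irreducible compact curve of geometric genus at least two. If $u$ is injective, it contains one of geometric genus two.
\end{theorem}

\begin{proof}
It suffices to find a holomorphic map $\psi$ from a compact connected Riemann surface, of genus two if $u$ is injective, such that $\psi_*$ has non-abelian image. Indeed, $\psi$ factors through the normalization of its image.

If $u$ is not injective, then $\ker u$ is an infinite normal subgroup of $\Gamma$, so it has full limit set. Apply Theorem \ref{Main} to $\ker u$, with $\Gamma_0$ non-abelian, and compose with the covering $(\ker u)\backslash G\to M(u,\Gamma)$.

Assume now that $u$ is injective. Take a non-abelian free subgroup of $\Gamma$. Its image under $u$ is Zariski dense in $G$. So the subgroup contains non-commuting elements $\gamma_0,\gamma_1$ such that, with $\gamma_\infty=(\gamma_0\gamma_1)^{-1}$, none of $u(\gamma_0),u(\gamma_1),u(\gamma_\infty)$ has trace $\pm2$. The group $\langle\gamma_0,\gamma_1\rangle$ and its image under $u$ are free of rank two, hence irreducible.

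\emph{Choice of the exponents.} Let $\gamma$ be one of $\gamma_0,\gamma_1,\gamma_\infty$. It is loxodromic. Its trace differs from that of $u(\gamma)$, for otherwise the two would be conjugate and $(\gamma,u(\gamma))$ would have a fixed point in $G$. Let $e^{2\pi i\sigma_1}$ and $e^{2\pi i\sigma_2}$ be eigenvalues of $\gamma$ and $u(\gamma)$. We claim that they can be chosen so that $\delta=\sigma_1-\sigma_2$ is not real and
\begin{equation}\label{weight}
\sigma_1+\sigma_2=\theta+r\delta,\qquad r\in\R,\quad0<\theta<1 .
\end{equation}
Start with ${\rm Im}\,\sigma_1>0\ge{\rm Im}\,\sigma_2$, and define real numbers $\theta$ and $r$ by the equation in \eqref{weight}. Then $-1<r\le1$. If $r=1$, then $\theta=2\sigma_2\notin\Z$. If $r=0$, then $\theta=\sigma_1+\sigma_2\notin\Z$, since the traces differ. In the other cases, adding $1$ to $\sigma_1$ adds $1-r\notin\Z$ to $\theta$. So we can always arrange that $\theta\notin\Z$. Adding $\pm1$ to both exponents adds $\pm2$ to $\theta$, and changing both signs changes the sign of $\theta$. This proves the claim. Choose $g$ and $h$ such that $\gamma=g[e^{2\pi i\sigma_1}]g^{-1}$ and $u(\gamma)=h[e^{2\pi i\sigma_2}]h^{-1}$.

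\emph{Gluing.} Let $C$ be the disjoint union of two copies of $\PP^1$, each punctured at $0,1,\infty$. On the first copy, apply Lemma \ref{pants} with the holonomies $(\gamma,u(\gamma))$. On the second, use the mirror image of this representation. Its holonomies are the inverses of those of the first, so we can take the same exponents, with $g'=gw$ and $h'=hw$. Pair the corresponding ends, and apply Proposition \ref{glue}.

For each of the three pairs, let $\zeta$ vary in a small closed disc around a logarithm of $\kappa(\mathbf m_0)$. Let $k\in\Z$, and put
\[
\tau=\frac{\zeta+2\pi ik}{\delta},\qquad z_1=e^{\sigma_1\tau},\qquad z_2=e^{\sigma_2\tau},\qquad p=z_1z_2,\qquad q=e^\tau/p .
\]
Then $z_1/z_2=e^\zeta$, and the element $\vartheta$ of \eqref{close2} is the identity. Since $\delta\notin\R$, we have ${\rm Re}\,\tau\to-\infty$ when $k$ tends to infinity with a suitable sign. By \eqref{weight},
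\[
|p|=e^{\theta\,{\rm Re}\,\tau+r\,{\rm Re}\,\zeta}\qquad\text{and}\qquad|q|=e^{(1-\theta){\rm Re}\,\tau-r\,{\rm Re}\,\zeta}
\]
then tend to zero, uniformly in $\zeta$. So, when the three integers $k$ are large, Brouwer's theorem solves the three equations $\zeta=\log\kappa(\mathbf m)$. This gives \eqref{close1}.

We obtain a $\Lambda$--curve on a compact connected surface $X$ of genus two, that is, a holomorphic map $\psi\colon X\to M(u,\Gamma)$. The image of $\psi_*$ contains the free group $\langle\gamma_0,\gamma_1\rangle$.
\end{proof}

\end{document}
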